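# Convergence of the von Neumann–Richtmyer scheme for isentropic gas dynamics with shocks and vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the explicit von Neumann–Richtmyer scheme with linear-plus-quadratic artificial viscosity converges strongly, along subsequences, to entropy solutions of the one-dimensional isentropic Euler equations. The result holds for every γ > 1, for all time, and for all data of finite mass and energy, under a CFL condition. No bound on the numerical solution is assumed. As a corollary, the Euler equations are derived, past shock formation, from a fixed deterministic chain of particles. For the purely quadratic viscosity of 1950 we prove convergence, for small mesh ratio, wherever the computed states stay bounded and away from vacuum.

## 1. The problem and the results

Let $\gamma>1$ and $\theta=(\gamma-1)/2$. We consider
$$\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p)_x=0,\qquad p=\tfrac{\theta^2}{\gamma}\rho^\gamma,\qquad x\in\mathbb R. \tag{1.1}$$
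Put
$$v=1/\rho,\qquad c=\rho^\theta,\qquad e=\tfrac{\theta}{2\gamma}c^2,\qquad Z=\theta\rho c,\qquad S=|u|+c,\qquad \mathcal E=\rho(\tfrac12u^2+e).$$
Then $dc=-Z\,dv$, $dp=Z\,dc$ and $de=-p\,dv$. The data satisfy only
$$\rho_0\ge0,\qquad \int\rho_0\,dx=1,\qquad E_0:=\int\mathcal E_0\,dx<\infty .$$
The mass and the pressure constant have been normalized by scaling.

By a *finite-energy entropy solution* we mean a distributional solution of (1.1) with data $(\rho_0,\rho_0u_0)$ such that:

- $\int\rho\,dx=1$ and $\int\mathcal E\,dx\le E_0$ for a.e. $t$;
- $\rho S^3\in L^1_{\rm loc}([0,\infty)\times\mathbb R)$;
- for all $0\le\varphi\in C_c^1([0,\infty)\times\mathbb R)$,
$$\iint \big(\mathcal E\varphi_t+(\mathcal E+p)u\,\varphi_x\big)\,dx\,dt+\int\mathcal E_0\,\varphi(0,x)\,dx\ge0. \tag{1.2}$$

### The scheme

Take $N$ particles of mass $h=1/N$, with positions $x_1<\dots<x_N$ and velocities $u_j$. For $1\le j\le N-1$ set
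$$\ell_j=x_{j+1}-x_j,\quad \rho_j=h/\ell_j,\quad \delta_j=u_{j+1}-u_j,\quad q_j=-\mu_j\delta_j,\quad P_j=p_j+q_j .$$
Here $q_j$ is the artificial viscosity. For $j\le0$ and $j\ge N$, all of $\rho_j,c_j,p_j,e_j,Z_j,\delta_j,\mu_j,q_j,P_j$ are zero. With $t_0=0$, time steps $\tau_n=t_{n+1}-t_n>0$ and $\lambda_n=\tau_n/h$, the scheme is
$$u_j^{n+1}=u_j^n-\lambda_n(P_j^n-P_{j-1}^n),\qquad x_j^{n+1}=x_j^n+\tau_nu_j^{n+1}. \tag{1.3}$$
For constant steps, reading $u^n$ as the velocity at time $t_n-\tau/2$, this is the staggered leapfrog scheme of von Neumann and Richtmyer [vNR]. They took $\mu$ proportional to $\rho|\delta|$. Landshoff [La] added a term proportional to $\rho c$, which gives the modern form; see [ML].

Let $\Xi:(0,1)\to\mathbb R$ be the quantile function of $\rho_0\,dx$. We start from
$$x_j^0=\Xi\big((j-\tfrac12)h\big),\qquad u_j^0=\frac1h\int_{(j-1)h}^{jh}u_0(\Xi(y))\,dy. \tag{1.4}$$
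Let $x_j(t)$ be the piecewise affine interpolation in time, and let $I_j(t)=(x_j(t),x_{j+1}(t))$ have length $\ell_j(t)$. The numerical solution is
$$(\rho^N,u^N)=\big(h/\ell_j(t),\ \dot x_j(t)\big)\ \text{ on } I_j(t),\qquad (\rho^N,u^N)=(0,0)\ \text{ elsewhere}. \tag{1.5}$$

### Previous results

**Difference schemes.** The Lax–Wendroff theorem [LaW] and its staggered versions [GHL] identify the limit, assuming that the numerical solutions are bounded and converge. Energy methods give dissipative measure-valued limits for certain finite volume schemes, and strong convergence while a smooth solution exists [FLM].

Strong convergence for large bounded data with shocks is known for the Lax–Friedrichs and Godunov schemes (Ding, Chen and Luo [DCL]). That proof uses invariant regions and dissipation in both equations. Chen and Liu [CL] treat Lax–Wendroff-type schemes by compensated compactness. Scheme (1.3) has no dissipation in the volume equation and no known invariant region.

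**Vanishing viscosity.** Chen and Perepelitsa [CP], building on [LPT, LeW], proved the inviscid limit of the Navier–Stokes equations. This does not apply to (1.3). Its shock layers are a few cells wide, so the discretization error there is as large as the viscous term.

**Particle systems.** Karafyllis and Papageorgiou [KP] proved that the time-continuous version of (1.3) converges to the Navier–Stokes equations when the physical viscosity is fixed, that is, when $\mu_j$ is of order $N$. The p-system has been derived beyond shocks from stochastic chains whose microscopic noise strength diverges with $N$ (Fritz [F], Marchesani and Olla [MO]). Undamped chains develop dispersive oscillations instead of shocks; see [HR].

To my knowledge, no previous result gives strong convergence of (1.3) for general data with shocks, or the corresponding limit for a deterministic chain with an $N$-independent force law.

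### New results

Assume that for all $n$ and $1\le j\le N-1$, at time level $n$,
$$\alpha\rho_jc_j\le\mu_j\le A\rho_j(c_j+|\delta_j|), \tag{V}$$
$$\tau_n\big(c_j+|\delta_{j-1}|+|\delta_j|+|\delta_{j+1}|\big)\le\nu\,\ell_j. \tag{CFL}$$
Condition (V) covers $\mu=\rho(k_1c+k_2|\delta|)$ for any $k_1>0$ and $k_2\ge0$. The quadratic part may be limited, or switched off in expansion.

**Theorem 1.** *Given $\gamma>1$ and $0<\alpha\le A$, there is $\nu=\nu(\gamma,\alpha,A)>0$ such that the following holds for all data as above and all $\mu_j^n,\tau_n$ satisfying (V) and (CFL).*

*(a) The particles never cross, and the discrete energy is nonincreasing. For fixed $N$, the largest step allowed by (CFL) has a positive lower bound independent of $n$ and of the earlier steps.*

*(b) Suppose $\sum_n\tau_n=\infty$ for each $N$. Then every subsequence of $(\rho^N,\rho^Nu^N)$ has a further subsequence that converges in $L^1((0,T)\times\mathbb R)$, for every $T$, to a finite-energy entropy solution.*

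**Corollary 2 (hydrodynamic limit).** *Let $\mu(\rho,\delta)$ be locally Lipschitz for $\rho>0$ and satisfy (V). Put $f(r,\delta)=p(1/r)-\mu(1/r,\delta)\delta$, and consider the chain with free ends*
$$\ddot\xi_j=f(\xi_j-\xi_{j-1},\dot\xi_j-\dot\xi_{j-1})-f(\xi_{j+1}-\xi_j,\dot\xi_{j+1}-\dot\xi_j),\qquad 1\le j\le N.$$
*If $x_j(t)=\xi_j(Nt)/N$ has initial data (1.4), then the fields (1.5) satisfy the conclusion of Theorem 1(b).*

**Theorem 3 (purely quadratic viscosity).** *Given $\gamma,\alpha,A$ and $M\ge1$, there is $\lambda_0>0$ with the following property. Fix $0<\lambda\le\lambda_0$, take $\tau=\lambda h$, and let $\Omega\subset(0,\infty)\times(0,1)$ be open. Suppose that, along a sequence $N\to\infty$, the scheme (1.3) holds at all grid points $(n\tau,jh)\in\Omega$, with*
$$\alpha\rho_j|\delta_j|\le\mu_j\le A\rho_j|\delta_j|,\qquad M^{-1}\le\rho_j\le M,\qquad |u_j|\le M .$$
*Then a subsequence of the step functions with values $(v_j^n,u_j^n)$ on $[n\tau,(n+1)\tau)\times[jh,(j+1)h)$ converges a.e. in $\Omega$. The limit satisfies, in distributions,*
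$$v_t=u_y,\qquad u_t+p_y=0,\qquad (\tfrac12u^2+e)_t+(pu)_y\le0 .$$

Theorem 1 needs the linear viscosity in expansion as well as in compression. Theorem 3 is conditional on the stated bounds. Uniqueness of the limits is not claimed.

### The idea

The key observation of [KP] is that the particle system dissipates a second energy, a discrete form of the functional of Kanel' [K] and Bresch–Desjardins [BD]. For $\mu=Z$ it is obtained by replacing $u_j$ with the effective velocity $u_j+c_j-c_{j-1}$.

We keep only the cross term of this functional. When the viscosity acts at the mesh scale, this term controls the density jumps for every viscosity satisfying (V), and it survives explicit time stepping. The two dissipations together bound the full discretization error in the entropy balances, with the correct weights at vacuum. A variant of the cross term removes the quadratic errors in Theorem 3.

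## 2. Tools

Let $\omega$ be the probability measure on $(-1,1)$ with density proportional to $(1-s^2)^\beta$, where $\beta=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. For $\psi\in C^2(\mathbb R)$ define
$$H(c,u)=\int\psi(u+cs)\,d\omega,\qquad Q(c,u)=Z\int s\,\psi(u+cs)\,d\omega,$$
$$\eta^\psi=\rho H,\qquad \zeta^\psi=\rho uH+Q.$$
The pairs $(\eta^\psi,\zeta^\psi)$ are the weak entropy pairs of [LPT]. An integration by parts in $s$, using $2\beta+2=1+1/\theta$, gives
$$Q_u=ZH_c,\qquad Q_c=ZH_u,\qquad\text{hence}\qquad H_v=-Q_u,\qquad H_{vv}=Z^2H_{uu}. \tag{2.1}$$
The choices $\psi=1,\ s,\ s^2/2$ give $(H,Q)=(1,0),\ (u,p),\ (\frac12u^2+e,\,pu)$.

Let $\mathcal P$ be the class of $\psi\in C^2$ with $\psi'$ and $\psi''$ bounded. For $\psi\in\mathcal P$, the function $H$ is Lipschitz in $(c,u)$, and
$$|Q|\le C_\psi p,\qquad |Q_u|+|Q_c|\le C_\psi Z,\qquad |\eta^\psi|+|\zeta^\psi|\le C_\psi\rho(1+S^2). \tag{2.2}$$
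For $\psi\in C_c^2$, [CP, Lemma 2.1] gives
$$|\eta^\psi|+|\zeta^\psi|\le C_\psi\rho\quad(\gamma\le3),\qquad |\eta^\psi|+|\zeta^\psi|\le C_\psi\rho(1+c)\quad(\gamma>3). \tag{2.3}$$

We use three known theorems.

**Theorem A** (Chen–Perepelitsa). *Let $\gamma>1$, and let $(\rho^k,u^k)$ be measurable on $(0,\infty)\times\mathbb R$ with $\rho^k\ge0$. Suppose $(\rho^k)^{\gamma+1}+\rho^k(S^k)^3$ is bounded in $L^1$ on bounded sets. Suppose also that $\partial_t\eta^\psi(\rho^k,u^k)+\partial_x\zeta^\psi(\rho^k,u^k)$ is precompact in $H^{-1}_{\rm loc}$ for each $\psi\in C_c^2$. Then a subsequence of $(\rho^k,\rho^ku^k)$ converges a.e.*

This is the compactness framework of [CP, §§5–8]. See also [CHLWW, Theorem 2.2] for $\gamma<3$.

**Theorem B** (DiPerna [D]). *Let $(v^k,u^k)$ take values in a compact rectangle in $\{v>0\}$. Suppose $\partial_tH(v^k,u^k)+\partial_yQ(v^k,u^k)$ is precompact in $H^{-1}_{\rm loc}(\Omega)$ for every smooth solution $(H,Q)$ of (2.1) on that rectangle. Then a subsequence converges a.e. in $\Omega$.*

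**Theorem C** (Marcinkiewicz; see [St, Ch. IV], and [J] for the transfer to $\mathbb Z^2$). *Let $m$ be a $2\pi$-periodic symbol with $|\vartheta_1^k\vartheta_2^l\partial_1^k\partial_2^lm|\le C_0$ for $k,l\in\{0,1\}$ and $0<|\vartheta_i|<\pi$. Then $m$ is a Fourier multiplier on $\ell^3(\mathbb Z^2)$ with norm at most $CC_0$.*

We also need a variant of Murat's lemma.

**Lemma 2.1.** *Let $W_k$ be planar vector fields bounded in $L^r_{\rm loc}$, where $2<r<\infty$. Suppose $\operatorname{div}W_k=f_k+\operatorname{div}\varepsilon_k$, where each $f_k$ and $\varepsilon_k$ is locally bounded, $(f_k)$ is bounded in $L^1_{\rm loc}$, and $\varepsilon_k\to0$ in $L^1_{\rm loc}$. Then $\operatorname{div}W_k$ is precompact in $H^{-1}_{\rm loc}$.*

*Proof.* Multiplying $W_k$ and $\varepsilon_k$ by a cutoff preserves the hypotheses, so we may assume a common compact support. The field $W_k'=\nabla\Delta^{-1}\operatorname{div}W_k$ is bounded in $L^r$ and has the same divergence as $W_k$. It equals $\nabla\Delta^{-1}f_k+\nabla\Delta^{-1}\operatorname{div}\varepsilon_k$.

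The first term is precompact in $L^1_{\rm loc}$, being a convolution with a fixed locally integrable kernel. The second tends to zero in measure, by the weak $(1,1)$ Calderón–Zygmund inequality. Since $r>2$, the sequence $W_k'$ is precompact in $L^2_{\rm loc}$. ∎

## 3. The two dissipation estimates

In Sections 3 and 4, $C$ depends only on $\gamma,\alpha,A$, and $\nu\le1$ is decreased finitely many times. We drop the index $n$ and write $+$ for level $n+1$. Put
$$w_j=u_j^+,\qquad a_j=w_j-u_j=-\lambda(P_j-P_{j-1}),\qquad g_j=c_j-c_{j-1},$$
$$d_j=\mu_j\delta_j^2,\qquad b_j=g_j(p_j-p_{j-1})\ge0,\qquad D_j=\sum_{|k-j|\le1}\big(d_k+b_k+a_k^2/\lambda\big),$$
with $a_k=0$ for $k\notin[1,N]$. By (V) and (CFL),
$$Z_j\le C\mu_j,\qquad \lambda Z_j\le\theta\nu,\qquad \lambda\mu_j\le A\nu. \tag{3.1}$$

**Lemma 3.1.** *For small $\nu$ and $1\le j\le N-1$,*
$$\lambda\rho_j|\delta_j^+|\le\tfrac12,\qquad |c_j^+-c_j|\le C\lambda Z_j|\delta_j^+|, \tag{3.2}$$
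$$Z_j(\delta_j^+)^2\le Cd_j+C\nu\,(a_j^2+a_{j+1}^2)/\lambda. \tag{3.3}$$
*In particular, $\frac12\le\ell_j(t)/\ell_j\le\frac32$ during the step. For $1\le j\le N$, $k\in\{j-1,j\}$ and $r\ge1$,*
$$|q_kg_j|\le r\,d_k+Cb_j/r. \tag{3.4}$$

*Proof.* Let $|k-j|\le1$. By (CFL),
$$\lambda^2\rho_j\rho_k\delta_k^2\le\nu^2,\qquad \lambda^2\rho_j\rho_kc_k^2\le\max(\lambda\rho_jc_j,\lambda\rho_kc_k)^2\le\nu^2.$$
We have $|P_k|\le C\rho_k(c_k^2+\delta_k^2)$ and $\delta_j^+=\delta_j+a_{j+1}-a_j$. Hence $\lambda\rho_j|\delta_j^+|\le\nu+C\nu^2\le\frac12$. The rest of (3.2) follows from $v_j^+-v_j=\lambda\delta_j^+$. The formula for $\delta_j^+$ and (3.1) give (3.3).

Since $p/c$ increases with $c$, we have $p(c)-p(c')\ge (c-c')p(c)/c$ for $c'<c$. Therefore $\max(Z_{j-1},Z_j)g_j^2\le Cb_j$. If $|g_j|\le r|\delta_k|$, then $|q_kg_j|\le rd_k$. Otherwise $|\delta_k|\le|g_j|/r\le\max(c_{j-1},c_j)$. Then (V) gives $\mu_k\le C\max(Z_{j-1},Z_j)$, so $|q_kg_j|\le Cb_j/r$. ∎

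Together with (3.1) and the formula for $a_j$, the lemma gives
$$Z_j(\delta_j^+)^2+|q_j\delta_j^+|+(|q_{j-1}|+|q_j|)|g_j|+|a_jg_j|/\lambda\le CD_j. \tag{3.5}$$

**Proposition 3.2.** *The energy $E^n=h\sum_j(\frac12(u_j^n)^2+e_j^n)$ is nonincreasing, $E^0\le E_0$, and*
$$\sum_n\tau_n\sum_jD_j^n\le CE_0. \tag{3.6}$$

*Proof.* Each initial cell contains $\rho_0$-mass exactly $h$. Jensen's inequality, applied to $u^2$ and to $\rho e(\rho)$, gives
$$h(u_j^0)^2\le\int_{(j-1)h}^{jh}u_0(\Xi)^2\,dy,\qquad he_j^0\le\int_{(j-1/2)h}^{(j+1/2)h}e(\rho_0(\Xi))\,dy\quad(j<N). \tag{3.7}$$
Thus $E^0\le E_0$.

For one step we have
$$\tfrac12(w_j^2-u_j^2)=w_ja_j-\tfrac12a_j^2,\qquad \sum_j w_ja_j=\lambda\sum_j P_j\delta_j^+ .$$
Taylor's formula and (3.2) give $e_j^+-e_j\le-\lambda p_j\delta_j^++C\lambda^2Z_j^2(\delta_j^+)^2$. Consequently
$$\frac{E^+-E}{\tau}\le\sum_j\Big(q_j\delta_j^+-\frac{a_j^2}{2\lambda}+C\nu Z_j(\delta_j^+)^2\Big).$$
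Now $q_j\delta_j^+\le-d_j+8\lambda q_j^2+(a_j^2+a_{j+1}^2)/(16\lambda)$, and $\lambda q_j^2\le A\nu d_j$. By (3.3), for small $\nu$,
$$\frac{E^+-E}{\tau}\le-\frac12\sum_jd_j-\frac1{4\lambda}\sum_ja_j^2. \tag{3.8}$$

Next consider the cross term $B=h\sum_ju_jg_j$, which satisfies $|B|\le CE$. Summation by parts gives
$$B^+-B=-\tau\sum_jb_j-\tau\sum_jg_j(q_j-q_{j-1})-h\sum_j\delta_j^+(c_j^+-c_j).$$
Use (3.4) with a large fixed $r$ on the second sum, and (3.2)–(3.3) on the third. This yields
$$\frac{B^+-B}{\tau}\le-\frac12\sum_jb_j+C\sum_j\big(d_j+a_j^2/\lambda\big). \tag{3.9}$$
Summing (3.8) and then (3.9) in time proves (3.6). ∎

In particular,
$$|u_j^n|+c_j^n\le C\sqrt{E_0/h}. \tag{3.10}$$
This bounds the largest admissible step from below, and Theorem 1(a) is proved.

## 4. Discrete entropy balances

Fix $\psi\in\mathcal P$. Put $H_j=H(c_j,u_j)$ and $F_0=F_N=0$, and define
$$F_j=Q(c_j,w_{j+1})+q_jH_u(c_j,w_{j+1})\qquad(1\le j<N),$$
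$$R_j=\frac{H_j^+-H_j}{\lambda}+F_j-F_{j-1}\qquad(1\le j\le N).$$
With the convention $w_{N+1}=w_N$, set
$$\begin{aligned}
Y_j&=H(c_j^+,w_j)-H(c_j,w_j)+\lambda\delta_j^+Q_u(c_j,w_j),\\
K_j(c)&=\int_{u_j}^{w_j}\big(H_u(c,w_j)-H_u(c,z)\big)\,dz,\qquad K_j=K_j(c_j),\\
G_j&=H_u(c_j,w_{j+1})-H_u(c_j,w_j),\\
X_j&=\big[Q(c_j,w_{j+1})-Q(c_j,w_j)-\delta_j^+Q_u(c_j,w_j)\big]\\
&\quad+\int_{c_{j-1}}^{c_j}\big(H_u(c,w_j)-H_u(c_j,w_j)\big)Z(c)\,dc\\
&\quad+q_{j-1}\big[H_u(c_j,w_j)-H_u(c_{j-1},w_j)\big].
\end{aligned}$$
By these definitions,
$$H_j^+-H_j=Y_j-\lambda\delta_j^+Q_u(c_j,w_j)+a_jH_u(c_j,w_j)-K_j.$$
Substituting $a_j=-\lambda(P_j-P_{j-1})$ and using $Q_c=ZH_u$, we obtain the exact identity
$$R_j=\frac{Y_j-K_j}{\lambda}+q_jG_j+X_j. \tag{4.1}$$
By (2.1), $Y_j$ is a Taylor remainder in $v$:
$$Y_j=\tfrac12\lambda^2(\delta_j^+)^2Z(c')^2H_{uu}(c',w_j)\quad\text{for some $c'$ between $c_j$ and $c_j^+$}. \tag{4.2}$$

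Since $Q_{uu}=ZH_{cu}$, (3.5) gives
$$|X_j|\le\|H_{cu}\|_\infty\big(Z_j(\delta_j^+)^2+b_j+|q_{j-1}g_j|\big)\le C\|H_{cu}\|_\infty D_j. \tag{4.3}$$
Both $|H_{uu}|$ and $|H_{cu}|$ are at most $\|\psi''\|_\infty$. In particular $|K_j|\le\frac12\|\psi''\|_\infty a_j^2$ and $|G_j|\le\|\psi''\|_\infty|\delta_j^+|$. Using (3.5) again, we conclude that
$$|R_j|\le C\|\psi''\|_\infty D_j. \tag{4.4}$$

The energy flux is cubic, and we will not have its uniform integrability. To obtain (1.2) we therefore truncate the energy on a logarithmic scale. For $0<\sigma<1$ let
$$\chi(r)=\min\{1,\,(1-\sigma\log(\sigma r))_+\},\qquad \psi_\sigma''(s)=\chi(|s|),\qquad \psi_\sigma(0)=\psi_\sigma'(0)=0.$$
Then $\psi_\sigma\in\mathcal P$ and $0\le\psi_\sigma\le s^2/2$, with $\psi_\sigma=s^2/2$ for $|s|\le1/\sigma$. The function $\chi$ is nonincreasing, and $|\chi(r)-\chi(r')|\le\sigma|\log(r/r')|$.

**Lemma 4.1.** *For $\psi=\psi_\sigma$ there are numbers $\Theta_j$, with $\Theta_0=\Theta_N=0$ and $0\le\Theta_j\le16\lambda\mu_jD_j$, such that*
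$$R_j\le\Theta_j-\Theta_{j-1}+C\sigma(D_j+D_{j+1}).$$

*Proof.* **Step 1: the Hessian.** The integrals $\int\big|\log|u+cs|\big|\,d\omega$ are bounded on $\{|u|+c=1\}$. For $c\le\frac14$ this holds because $\frac12\le|u+cs|\le1$. For $c>\frac14$ use Cauchy–Schwarz, since the density of $\omega$ is in $L^2$. By scaling,
$$\int\big|\chi(|u+cs|)-\chi(|u|+c)\big|\,d\omega\le C\sigma.$$
Since $\int s\,d\omega=0$ and $\chi$ is nonincreasing, it follows that
$$|H_{cu}|\le C\sigma,\qquad \chi(|u|+c)\le H_{uu}\le\chi(|u|+c)+C\sigma. \tag{4.5}$$

**Step 2: one cell.** For $j<N$ we claim that
$$Y_j/\lambda+q_jG_j\le32\mu_j\big(K_j(c_j)+K_{j+1}(c_j)\big)+C\sigma D_j. \tag{4.6}$$
Put $\chi_j=\chi(|w_j|+|\delta_j^+|+c_j)$. By (4.5), $\delta_j^+G_j\ge\chi_j(\delta_j^+)^2$. In (4.2), $c'$ is comparable to $c_j$, so
$$H_{uu}(c',w_j)\le\chi_j+\sigma|\delta_j^+|/c_j+C\sigma.$$
Also $\lambda Z_j|\delta_j^+|/c_j\le\theta$ by (3.2). Hence
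$$Y_j/\lambda\le C\nu Z_j\delta_j^+G_j+C\sigma Z_j(\delta_j^+)^2.$$
For small $\nu$ we have $C\nu Z_j\le\mu_j/2$, and so
$$Y_j/\lambda+q_jG_j\le\mu_j(\tfrac12\delta_j^+-\delta_j)G_j+C\sigma D_j.$$

Every $K_k(c)$ is nonnegative. Thus (4.6) holds unless $\frac12\delta_j^+-\delta_j$ and $\frac12\delta_j^+$ are nonzero and have the same sign. In that case, note that their sum is $a_{j+1}-a_j$. Choose $k\in\{j,j+1\}$ with $a:=|a_k|=\max(|a_j|,|a_{j+1}|)$. Then
$$|\delta_j^+|\le4a,\qquad |\tfrac12\delta_j^+-\delta_j|\le2a.$$
With $r=|w_k|+a+c_j$, (4.5) gives $K_k(c_j)\ge\frac12a^2\chi(r)$ and
$$|G_j|\le\int_{w_k-4a}^{w_k+4a}\Big(\chi(r)+\sigma\log\big(1+\tfrac{5a}{|z|}\big)+C\sigma\Big)dz\le8a\chi(r)+C\sigma a.$$
Therefore $\mu_j(\frac12\delta_j^+-\delta_j)G_j\le32\mu_jK_k(c_j)+C\sigma\mu_ja^2$. Since $\mu_ja^2\le CD_j$, this proves (4.6).

**Step 3: assembling the terms.** By (4.5) and (3.5),
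$$|K_{j+1}(c_j)-K_{j+1}|\le C\sigma|a_{j+1}g_{j+1}|\le C\sigma\lambda D_{j+1}.$$
Put $\Theta_j=32\mu_jK_{j+1}$ for $1\le j<N$. The stated bound on $\Theta_j$ follows from $K_{j+1}\le\frac12a_{j+1}^2$. If $64A\nu\le1$, then $32(\mu_{j-1}+\mu_j)\le1/\lambda$, so
$$(32\mu_j-1/\lambda)K_j\le-\Theta_{j-1}.$$
Now combine (4.1), (4.3) and (4.6). For $j=N$, use $Y_N=G_N=0$ in place of (4.6). ∎

## 5. From the grid to the continuum

Fix $L>0$, let $\Pi_L=(0,L)\times(-L,L)$, and take $N$ large. In Sections 5 and 6, constants may also depend on the data, on $L$ and on $\psi$, but never on $N$. A quantity written without a time argument is taken at level $n$ when $t\in[t_n,t_{n+1})$.

First, the time steps are automatically small:
$$\lambda_n\le C\qquad\text{for }t_n\le L. \tag{5.1}$$
Indeed, $h\sum_j|x_j^n-x_j^0|^2\le2E_0t_n^2$. Hence at least $N/2$ particles lie in a fixed bounded interval. Some cell then has $\rho_j\ge1/C$, and (CFL) in that cell gives (5.1).

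Cells near vacuum can be long, so we use an auxiliary reconstruction that keeps the mass of each particle close to it. Put
$$\rho_*=h^{1/(\gamma+1)},\qquad \ell_*=h/\rho_*\le\sqrt h.$$
Set $I_N(t)=(x_N(t),\infty)$ and $\ell_N(t)=\infty$. For $1\le j\le N$ let
$$\tilde\ell_j(t)=\min(\ell_j(t),\ell_*),\qquad J_j(t)=\big(x_j(t),\,x_j(t)+\tilde\ell_j(t)\big).$$
Define $\tilde U=(\tilde\rho,\tilde u)=(h/\tilde\ell_j(t),\,w_j)$ on $J_j(t)$, and $\tilde U=(0,0)$ elsewhere.

On $J_j(t)$ put $z=(x-x_j(t))/\tilde\ell_j(t)$ and
$$V=w_j+z\,\tilde\ell_j'(t),\qquad \mathsf H=H_j+\frac{t-t_n}{\tau_n}(H_j^+-H_j),\qquad \mathsf F=(1-z)F_{j-1}+zF_j.$$
Set $\mathsf F=F_j$ on $I_j\setminus J_j$, and $\mathsf F=0$ for $x<x_1(t)$. Then $\mathsf F$ is continuous in $x$. Each density $h\mathbf 1_{J_j}/\tilde\ell_j$ solves the continuity equation with velocity $V$. Therefore, in distributions,
$$\partial_t(\tilde\rho\,\mathsf H)+\partial_x(\tilde\rho\,V\mathsf H+\mathsf F)=\mathsf R:=\sum_jR_j\,\frac{\mathbf 1_{J_j}}{\tilde\ell_j}. \tag{5.2}$$
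By (4.4) and (3.6),
$$\|\mathsf R\|_{L^1}\le C(\gamma,\alpha,A)\,E_0\|\psi''\|_\infty. \tag{5.3}$$

**Lemma 5.1.** *For $\psi\in\mathcal P$, both $\tilde\rho\,\mathsf H-\eta^\psi(\tilde U)$ and $\tilde\rho\,V\mathsf H+\mathsf F-\zeta^\psi(\tilde U)$ tend to zero in $L^1(\Pi_L)$.*

*Proof.* **The transported terms.** Write $\|f\|^2=\int_0^L\!\int_{\mathbb R}\tilde\rho f^2\,dx\,dt$, and regard a quantity indexed by $j$ as a function on $J_j(t)$. By (3.2), (3.5), (3.6) and (5.1),
$$\|a\|^2+\|c^+-c\|^2\le C\int_0^Lh\lambda\sum_jD_j\,dt\le Ch.$$
Moreover $|\tilde c-c_j|\le|c_j^+-c_j|+\rho_*^\theta$ on $J_j$. Since $H$ is Lipschitz,
$$\|\tilde c-c^+\|+\|\mathsf H-H(\tilde c,\tilde u)\|\to0. \tag{5.4}$$
For a.e. $t$ we have $|V-w_j|\le|\delta_j^+|\mathbf 1_{\{\ell_j(t)<\ell_*\}}$. If $\ell_j(t)<\ell_*$, then $\rho_j\ge\rho_*/2$, so $Z_j\ge\sqrt h/C$. Thus $\|V-\tilde u\|^2\le C\sqrt h$ by (3.5) and (3.6).

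The norms $\|1\|$, $\|\tilde u\|$ and $\|\mathsf H\|$ are bounded. By Cauchy–Schwarz, it only remains to show that $\mathsf F-Q(\tilde c,\tilde u)\to0$ in $L^1(\Pi_L)$.

**The remaining flux.** Put $Q_j=Q(c_j,w_j)$. On $I_j(t)$,
$$|\mathsf F-Q(\tilde c,\tilde u)|\le|F_j-Q_j|+\mathbf 1_{J_j}|F_{j-1}-Q_j|+|Q_j-Q(\tilde c,\tilde u)|.$$
We treat the three terms in order.

(i) We have $|F_j-Q_j|\le C(Z_j|\delta_j^+|+|q_j|)\le C\sqrt{\mu_jD_j}$, which vanishes for $j=N$. For $j<N$, (V) and (3.10) give
$$\ell_j\mu_j\le Ah(c_j+|\delta_j|)\le C\sqrt h. \tag{5.5}$$
By Cauchy–Schwarz,
$$\sum_j|I_j(t)\cap(-L,L)|\sqrt{\mu_jD_j}\le Ch^{1/4}\Big(\sum_jD_j\Big)^{1/2}.$$
The time integral is $O(h^{1/4})$.

(ii) We have $|F_{j-1}-Q_j|\le C(|p_j-p_{j-1}|+|q_{j-1}|)$. For $0<\epsilon<1$ we claim that
$$|p_j-p_{j-1}|+|q_{j-1}|\le C\epsilon(1+Z_j)+CD_j/\epsilon.$$
If $|g_j|\ge\epsilon$, multiply the left side by $|g_j|/\epsilon$ and use (3.5). If $|g_j|<\epsilon$, then $\rho_{j-1}+Z_{j-1}\le C(1+Z_j)$. This bounds the pressure jump, and it bounds $q_{j-1}$ when $|\delta_{j-1}|<\epsilon$. When $|\delta_{j-1}|\ge\epsilon$, use $|q_{j-1}|\le d_{j-1}/\epsilon$. The claim follows.

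Since $\sum_j|J_j|Z_j\le Ch\sum_jc_j\le C$, the second term contributes at most $C\epsilon+C\ell_*/\epsilon$. Take $\epsilon=\sqrt{\ell_*}$.

(iii) If $\ell_j(t)\le\ell_*$, the third term is at most $CZ_j|c_j^+-c_j|$. These cells contribute at most $C\|c\|\,\|c^+-c\|$, which tends to zero. On all other cells, both $Q_j$ and $Q(\tilde c,\tilde u)$ are $O(\rho_*^\gamma)$ by (2.2). ∎

The next lemma adapts the higher integrability arguments of [LPT, CP].

**Lemma 5.2.** *There is $C_L$, independent of $N$ and of $k\ge1$, such that*
$$\iint_{\Pi_L}\tilde\rho^{\gamma+1}\le C_L,\qquad \limsup_{N\to\infty}\iint_{\Pi_L}\tilde\rho\,\tilde S^2\min(\tilde S,k)\le C_L.$$

*Proof.* We first note that $|q_j|\le\frac12p_j+d_j+C$. For a small fixed $\epsilon$, the three terms cover, respectively, the cases $|\delta_j|\le\epsilon c_j$, $|\delta_j|\ge1$, and $\epsilon c_j<|\delta_j|<1$. Hence $p_j\le2P_j+2d_j+C$.

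Let $n'$ be the first index with $t_{n'}>L$. Summing the velocity equation gives
$$\sum_{n<n'}\tau_nP_j^n=h\sum_{i\le j}(u_i^0-u_i^{n'})\le2\sqrt{2E_0}.$$
With (3.6) and (5.1), this yields $\int_0^Lh\sum_jp_j\,dt\le C$. The first bound follows, because $\int\tilde\rho^{\gamma+1}dx\le h\sum_j(2\rho_j+\rho_*)^\gamma$.

For the second bound, let $\psi\in\mathcal P$ be the odd function with
$$\psi'(s)=\frac{k\sqrt{1+s^2}}{k+\sqrt{1+s^2}}.$$
It satisfies $|\psi''|\le1$, $|\psi(s)|\le1+s^2$ and $\psi'(s)\ge\frac12\min(|s|,k)$. The constants in the rest of this proof are independent of $k$.

Restricting the integral for $H_u$ to $su\ge0$ and $|s|\ge\frac12$ gives $H_u\ge C^{-1}\min(S,k)$. Since $H(c,0)=0$ and $Q=\int_0^cZH_u\,dc$, we get
$$\zeta^\psi=\rho uH+Q\ge C^{-1}\rho S^2\min(S,k).$$
Test (5.2) over $0<t<L$ against $\varphi(x)=\int_{-\infty}^x\mathbf 1_{(-L,L)}$. This is allowed because all terms have compact support in $x$. The energy bound and (5.3) give
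$$\iint_{\Pi_L}(\tilde\rho\,V\mathsf H+\mathsf F)\le CL(1+E_0).$$
Now apply Lemma 5.1 for each fixed $k$. ∎

## 6. Proofs of Theorem 1(b) and Corollary 2

**Compactness.** By Lemma 5.2 and a diagonal argument over integers $k$ and $L$, there are $k_N\to\infty$ such that
$$\sup_N\iint_{\Pi_L}\tilde\rho\,\tilde S^2\min(\tilde S,k_N)<\infty\qquad\text{for every }L.$$
Let $\hat U=\tilde U$ where $\tilde S\le k_N$, and $\hat U=(0,0)$ elsewhere. Then
$$\iint_{\Pi_L}\big(\hat\rho^{\gamma+1}+\hat\rho\hat S^3\big)\le C,\qquad \iint_{\Pi_L\cap\{\tilde S>k_N\}}\tilde\rho\,(1+\tilde S^2)\le C/k_N. \tag{6.1}$$
By (2.2), Lemma 5.1 remains true with $\hat U$ in place of $\tilde U$.

Let $\psi\in C_c^2$. By (2.3) and (6.1), the pair $(\eta^\psi,\zeta^\psi)(\hat U)$ is bounded in $L^r(\Pi_L)$ for some $r>2$. One can take $r=\gamma+1$ if $\gamma\le3$, and $r=(1+3\theta)/(1+\theta)$ if $\gamma>3$. By (5.2), (5.3) and Lemmas 5.1 and 2.1, its divergence is precompact in $H^{-1}_{\rm loc}$. Theorem A therefore gives a subsequence along which $(\hat\rho,\hat\rho\hat u)$ converges a.e., to $(\rho,m)$ say.

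By (6.1), $\hat\rho\to\rho$ in $L^1(\Pi_L)$. For measurable $\Sigma\subset\Pi_L$, Hölder's inequality gives
$$\iint_\Sigma\hat\rho\,(1+\hat S^2)\le C\Big(\iint_\Sigma\hat\rho\Big)^{1/3}.$$
So $\hat\rho(1+\hat S^2)$ is uniformly integrable, and it tends to zero in $L^1$ on $\Pi_L\cap\{\rho=0\}$. Thus $m=\rho u$, where we set $u=0$ on the vacuum set. By Vitali's theorem,
$$(\eta^\psi,\zeta^\psi)(\hat U)\to(\eta^\psi,\zeta^\psi)(\rho,u)\quad\text{in }L^1(\Pi_L),\qquad\text{for all }\psi\in\mathcal P. \tag{6.2}$$

Fatou's lemma gives $\rho S^3\in L^1(\Pi_L)$ and $\int\rho\,dx\le1$ for a.e. $t$. By (5.4), the energy of $\tilde U(t)$ differs from $E^{n+1}\le E_0$ by a quantity tending to zero in $L^1(0,L)$. Hence $\int\mathcal E\,dx\le E_0$ for a.e. $t$.

**The equations.** Let $\varphi\in C_c^1([0,\infty)\times\mathbb R)$, and let $\bar\varphi_j(t)$ be its average over $J_j(t)$. By (5.2), Lemma 5.1 and (6.2), for $\psi\in\mathcal P$,
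$$\iint\big(\eta^\psi(\rho,u)\varphi_t+\zeta^\psi(\rho,u)\varphi_x\big)+h\sum_jH_j^0\,\varphi(0,x_j^0)=-\int\sum_jR_j\bar\varphi_j\,dt+o(1). \tag{6.3}$$
For $\psi=1$ and $\psi=s$ we have $R_j=0$, by (4.4). The monotone function $\Xi$ is continuous a.e. By dominated convergence, the corresponding initial sums tend to $\int\rho_0\varphi(0,x)\,dx$ and $\int\rho_0u_0\varphi(0,x)\,dx$. Thus (1.1) holds with the prescribed data. Since $\rho u\in L_t^\infty L_x^1$, testing with expanding cutoffs shows that $\int\rho\,dx=1$ for a.e. $t$.

**The energy inequality.** Take $\varphi\ge0$ and $\psi=\psi_\sigma$. Since $H\le\frac12u^2+e$, (3.7) and dominated convergence give
$$\limsup_N\ h\sum_jH_j^0\,\varphi(0,x_j^0)\le\int\mathcal E_0\,\varphi(0,x)\,dx.$$
By Lemma 4.1,
$$\int\sum_jR_j\bar\varphi_j\,dt\le\int\sum_{j<N}\Theta_j(\bar\varphi_j-\bar\varphi_{j+1})\,dt+C(\gamma,\alpha,A)\,\sigma E_0\|\varphi\|_\infty .$$
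Using (5.1) and (5.5), we find
$$\Theta_j|\bar\varphi_j-\bar\varphi_{j+1}|\le C\|\varphi_x\|_\infty\,\lambda\mu_j(\ell_j+\ell_*)D_j\le C\|\varphi_x\|_\infty\sqrt h\,D_j.$$
So the $\Theta$ term tends to zero. In (6.3) let $N\to\infty$, and then let $\sigma\to0$. The second limit is justified by dominated convergence, since $|\eta^{\psi_\sigma}|\le C\rho S^2$ and $|\zeta^{\psi_\sigma}|\le C\rho S^3$ uniformly in $\sigma$. This proves (1.2).

**Convergence of the numerical solution.** The fields (1.5) differ from $\tilde U$ only on intervals $I_j(t)$ longer than $\ell_*$. At most $2L/\ell_*+2$ of these meet $(-L,L)$. In either reconstruction, they carry mass at most $2L\rho_*+2h$, which tends to zero. By Cauchy–Schwarz and the energy bound, their total absolute momentum also tends to zero.

With (6.1) and (6.2), this gives $(\rho^N,\rho^Nu^N)\to(\rho,\rho u)$ in $L^1(\Pi_L)$. Finally, $\int\rho^Ndx\le1=\int\rho\,dx$, so no mass escapes to infinity. By Cauchy–Schwarz, no momentum escapes either. The convergence therefore holds in $L^1((0,T)\times\mathbb R)$. ∎

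**Proof of Corollary 2.** The rescaled chain solves $\dot x_j=u_j$ and $h\dot u_j=-(P_j-P_{j-1})$. Its energy is nonincreasing. Hence velocities stay bounded, gaps stay bounded below, and the solution is global.

Fix $N$. By Theorem 1(a), every sufficiently small constant step $\tau$ satisfies (CFL). Scheme (1.3) is a consistent one-step method for this locally Lipschitz system. It therefore converges to the solution uniformly on $[0,N]$ as $\tau\to0$. Choose $\tau=\tau(N)$ so that the two densities, and the two momenta, differ by at most $1/N$ in $L^1((0,N)\times\mathbb R)$. Then apply Theorem 1(b). ∎

## 7. Proof of Theorem 3

We keep the notation of Sections 3 and 4. The identities (4.1) and (4.2) remain valid for every smooth solution $(H,Q)$ of (2.1), but (V) no longer holds. Take $\lambda\le1$. Constants $C$ may now depend on $M$, but not on $\lambda$. Put
$$\Lambda_j=|g_j|+|g_{j+1}|+|\delta_{j-1}|+|\delta_j|+|\delta_{j+1}|+|\delta_j^+|,$$
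$$\nabla_tf=(f^+-f)/\lambda,\qquad \nabla_yf_j=f_{j+1}-f_j.$$
Let $0\le\varphi\in C_c^\infty(\Omega)$, evaluated at grid points, and take $N$ large. Sums and the norms $\|\cdot\|_3$ are over $(n,j)\in\mathbb Z^2$, without weights. Error terms written as powers of $h$, or as $O(1)$, may depend on $\varphi$ and $\lambda$.

**Step 1: velocity jumps control density jumps.** We claim that
$$\|\varphi\Lambda\|_3\le C\|\varphi\delta\|_3+O(h^{1/3}). \tag{7.1}$$
Shifting $\varphi$ by one grid point, or commuting it with a difference operator, makes an error $O(h)$ at $O(h^{-2})$ points. Such an error has norm $O(h^{1/3})$.

Put $f_j=\varphi_jp_j$, $z_j=\varphi_ju_{j+1}$ and $r=\nabla_tz+\nabla_yf$. The scheme gives
$$|\nabla_tp_j|\le C|\delta_j^+|,\qquad \nabla_tu_{j+1}+\nabla_yp_j=-\nabla_yq_j,\qquad |q_j|\le C|\delta_j|.$$
Hence $\nabla_tf$, $\nabla_yz$ and $r$ all have norm at most $C\|\varphi\delta\|_3+O(h^{1/3})$.

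Let $s_1=(e^{i\vartheta_1}-1)/\lambda$ and $s_2=e^{i\vartheta_2}-1$ be the symbols of $\nabla_t$ and $\nabla_y$. Then
$$\widehat{\nabla_yf}=\frac{\bar s_1s_2\,\widehat{\nabla_tf}-s_1\bar s_2\,\widehat{\nabla_yz}+|s_2|^2\,\hat r}{|s_1|^2+|s_2|^2}.$$
The three multipliers are smooth functions of $(s_1,s_2)\in\mathbb C^2\setminus\{0\}$, homogeneous of degree zero. Also $|\vartheta_is_i'|\le\frac\pi2|s_i|$ for $|\vartheta_i|\le\pi$. So Theorem C applies, uniformly in $\lambda$. Since $|g_{j+1}|\le C|\nabla_yp_j|$, we obtain (7.1).

**Step 2: removing the quadratic errors.** Let $(H,Q)$ be a smooth solution of (2.1) on the rectangle of admissible states. Since $q=O(\delta^2)$,
$$a_j=-\lambda\big(Z_jg_j+O(\Lambda_j^2)\big),\qquad c_j^+-c_j=-\lambda\big(Z_j\delta_j^++O(\Lambda_j^2)\big).$$
Taylor expansion at $(c_j,w_j)$ gives
$$\frac{Y_j-K_j}{\lambda}=\tfrac\lambda2Z_j^2H_{uu}\big((\delta_j^+)^2-g_j^2\big)+O(\lambda\Lambda_j^3),$$
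$$X_j=\tfrac12Z_jH_{cu}\big((\delta_j^+)^2-g_j^2\big)+O(\Lambda_j^3),\qquad q_jG_j=O(\Lambda_j^3).$$

Put $\kappa=\frac12(H_{cu}+\lambda ZH_{uu})$, and choose a smooth $\Gamma(c,u)$ with $\Gamma_{cu}=\kappa$. Define
$$B_j=\Gamma(c_j,u_j)-\Gamma(c_{j-1},u_j),\qquad \Phi_j=\frac{\Gamma(c_j^+,w_{j+1})-\Gamma(c_j,w_{j+1})}{\lambda}.$$
For $\Gamma=cu$, $B_j$ would be the cross term of Section 3. We have exactly
$$\nabla_tB_j-(\Phi_j-\Phi_{j-1})=\frac1\lambda\int_{u_j}^{w_j}\!\!\int_{c_{j-1}}^{c_j}\kappa\,dc\,du-\frac1\lambda\int_{w_j}^{w_{j+1}}\!\!\int_{c_j}^{c_j^+}\kappa\,dc\,du.$$
The right side equals $Z_j\kappa(c_j,w_j)\big((\delta_j^+)^2-g_j^2\big)+O(\|\kappa\|_{C^1}\Lambda_j^3)$. Subtracting this identity from (4.1) cancels the quadratic terms:
$$\nabla_t(H_j-B_j)+(F_j+\Phi_j)-(F_{j-1}+\Phi_{j-1})=R_j',\qquad |R_j'|\le C_H\Lambda_j^3. \tag{7.2}$$

**Step 3: the energy.** For $H=\frac12u^2+e$ we have $X_j=0$ and $\kappa=\lambda Z/2$. Moreover $q_jG_j=q_j\delta_j^+=-d_j+O(\lambda\Lambda_j^3)$. Hence
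$$R_j'\le-\frac\alpha M|\delta_j|^3+C\lambda\Lambda_j^3.$$
By (7.1), if $\lambda_0$ is small enough,
$$\sum\varphi^3R'\le-\frac{\alpha}{2M}\|\varphi\delta\|_3^3+O(h). \tag{7.3}$$
On the other hand, summation by parts in (7.2) gives $\tau\sum\varphi^3R'=O(1)$, because the densities and fluxes there are bounded. Using (7.1) once more, we conclude that
$$\tau\sum\varphi^3\Lambda^3=O(1). \tag{7.4}$$
In particular, the step function $\Lambda$ tends to zero in $L^3_{\rm loc}(\Omega)$.

**Step 4: the limit.** Return to a general pair $(H,Q)$. On each grid rectangle, interpolate $H_j-B_j$ affinely in $t$. Interpolate the flux affinely in $y$, from $F_{j-1}+\Phi_{j-1}$ to $F_j+\Phi_j$.

By (7.2), the resulting vector field has divergence $R'/h$. This is bounded in $L^1_{\rm loc}$, by (7.4). The field differs from $(H,Q)(c_j,u_j)$ by $O(\Lambda_{j-1}+\Lambda_j+\Lambda_j^+)$, which tends to zero in $L^3_{\rm loc}$. Lemma 2.1 and Theorem B now give an a.e. convergent subsequence.

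The equations $\nabla_tv=\nabla_yu^+$ and $\nabla_tu_{j+1}=-\nabla_yP_j$ pass to the limit by summation by parts, since $q\to0$ in $L^1_{\rm loc}$. The distribution $(\frac12u^2+e)_t+(pu)_y$ is the limit of the corresponding $R'/h$, so it is a Radon measure. By (7.3), it is nonpositive on every $\varphi^3$. Such cubes approximate any nonnegative function in $C_c(\Omega)$ uniformly, with supports in a fixed compact set. The measure is therefore nonpositive. ∎
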